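\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{THM}{Theorem}[section]
\newtheorem{LEM}[THM]{Lemma}
\newtheorem{COR}[THM]{Corollary}
\newtheorem{PROP}[THM]{Proposition}
\newtheorem{OBS}[THM]{Observation}
\newtheorem{QUE}[THM]{Question}
\newcommand{\C}{\mathcal C}

\title{Short disjoint paths and the edit distance to minor-closed classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, for every minor-closed class $\C$ containing the edgeless graphs, a graph can be brought into $\C$ by deleting $O(k\log^{11}(k+2))$ edges, where $k$ is the value of a maximum fractional edge-packing of subgraphs outside $\C$. This is best possible up to the power of the logarithm. The proof extends low-diameter decompositions from single paths to disjoint paths with prescribed ends. For every fixed $p$, we also obtain two approximation algorithms for the shortest $p$ disjoint paths problem: one with a polylogarithmic ratio in randomized polynomial time, and one with a constant ratio in quasi-polynomial time.
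\end{abstract}

\section{Introduction}

What forces a graph to be far from a given class of graphs?

Let $\C$ be a class that is closed under subgraphs and contains all edgeless graphs. The \emph{edit distance} $e_\C(G)$ is the least number of edges whose deletion puts $G$ in $\C$. The obvious reason for it to be large is a large \emph{capacity} $\nu_\C(G)$, the maximum number of edge-disjoint subgraphs of $G$ outside $\C$. Kim, Norin and Oum~\cite{KNO} showed that $e_\C$ is bounded by a function of $\nu_\C$ for forests and for diamond-free graphs. They observed that this fails for planar graphs, and asked for the minimal minor-closed classes for which it fails. Raymond, Sau and Thilikos~\cite{RST} had asked whether it holds whenever $\C$ is defined by excluding one planar minor. Bruhn, Heinlein and Joos~\cite{BHJ} gave counterexamples in which the excluded minor is a ladder or a tree.

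Thus edge-disjoint obstructions do not explain the edit distance. We show that fractionally packed obstructions do, for every minor-closed class and with a nearly linear bound. The \emph{fractional capacity} $\nu^*_\C(G)$ is the largest total weight that can be given to the subgraphs of $G$ outside $\C$, with non-negative weights, so that the subgraphs containing any one edge have total weight at most~$1$. Clearly $\nu_\C\le\nu^*_\C\le e_\C$.

\begin{THM}\label{t:main}
Let $\mathcal H$ be a finite set of graphs, each with at least one edge, and let $\C$ be the class of graphs containing no subdivision of a member of $\mathcal H$. There is a constant $c$ such that every graph $G$ satisfies
\[ e_\C(G)\le c\,\nu^*_\C(G)\log^{11}\bigl(\nu^*_\C(G)+2\bigr). \]
\end{THM}

By the graph minor theorem~\cite{GM20}, every minor-closed class containing the edgeless graphs has this form. If $K_2\in\C$, the same bound holds for the vertex-brittleness of~\cite{KNO}, which is at most $2e_\C$. Neither the logarithm nor the finiteness of $\mathcal H$ can be dropped.

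\begin{PROP}\label{p:example}
\leavevmode
\begin{enumerate}
\item[(i)] For every proper minor-closed class $\C$ containing all forests, there are graphs with arbitrarily large $e_\C$ and with $e_\C=\Omega(\nu^*_\C\log\nu^*_\C)$.
\item[(ii)] There is a class $\C$, closed under topological minors, for which $e_\C$ is not bounded by any function of $\nu^*_\C$.
\end{enumerate}
\end{PROP}

The closest earlier results concern vertex deletion. Liu~\cite{Liu} proved a half-integral Erd\H os--P\'osa theorem for subdivisions. For minors, Paul, Protopapas, Thilikos and Wiederrecht~\cite{PPTW} obtained the bound $2^{k^{O(1)}}$, and for planar minors the bound $O(k\log k)$ holds integrally~\cite{CHJR}. These results do not control the edit distance, since a graph can be one vertex and arbitrarily many edges away from~$\C$.

We deduce Theorem~\ref{t:main} from a decomposition theorem. A \emph{linkage} of \emph{order} $p$ is a union of $p$ vertex-disjoint paths, which may be single vertices. Two linkages are \emph{equivalent} if their paths join the same pairs of ends. Given non-negative edge lengths $x$, the \emph{length} $x(L)$ of a subgraph $L$ is the sum of the lengths of its edges.

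\begin{THM}\label{t:ldd}
For every $p$ there is a constant $c$ with the following property. Let $G$ be a graph with edge lengths $x$, and let $\Lambda>0$ and $m\ge2$ satisfy $x(G)\le m\Lambda$. There is a random set $X\subseteq E(G)$, containing all edges longer than $\Lambda$, such that
\begin{enumerate}
\item[(i)] $\Pr[e\in X]\le c\,(\log^{11}m)\,x(e)/\Lambda$ for every edge $e$, and
\item[(ii)] for every outcome, every linkage of order at most $p$ in $G\setminus X$ is equivalent to a linkage in $G$ of length at most $\Lambda$.
\end{enumerate}
\end{THM}

For $p=1$ this is, apart from the exponent, the classical low-diameter decomposition~\cite{Bartal,GVY,LR}. Region growing has been extended to several disjoint paths between two terminals in work on multiroute cuts~\cite{CMVZ,KS}. Here the pairing of the ends is prescribed, so flow duality does not apply directly.

The \emph{shortest $p$ disjoint paths problem} asks for a linkage of minimum length joining $p$ given pairs of vertices in an undirected graph. Bj\"orklund and Husfeldt~\cite{BH} solved it in randomized polynomial time for $p=2$ and unit lengths. For $p\ge3$ we know of no earlier polylogarithmic approximation in general graphs.

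\begin{THM}\label{t:alg}
For every fixed $p$, the shortest $p$ disjoint paths problem in $n$-vertex graphs can be approximated
\begin{enumerate}
\item[(i)] within a factor $O(\log^{11}n)$ in randomized polynomial time, and
\item[(ii)] within a constant factor in time $n^{O(\log n)}$.
\end{enumerate}
\end{THM}

The step from the decomposition to the edit distance is short, so we give it here.

\begin{proof}[Proof of Theorem~\ref{t:main} from Theorem~\ref{t:ldd}]
Choose $p\ge|V(H)|+|E(H)|$ for all $H\in\mathcal H$, and let $k=\nu^*_\C(G)$. By linear programming duality there are lengths $x$ with $x(G)=k$ such that every subgraph outside $\C$ has length at least $1$. Apply Theorem~\ref{t:ldd} with $\Lambda=1/(2p+2)$ and $m=(k+2)/\Lambda$. Some outcome satisfies $|X|=O(k\log^{11}(k+2))$.

Suppose that $G\setminus X$ contains a subdivision of some $H\in\mathcal H$. Remove its edges at the branch vertices. There are at most $2p$ of them, each of length at most $\Lambda$. What remains is a linkage of order at most $p$ in which the branch vertices are one-vertex paths. Replace it by an equivalent linkage of length at most $\Lambda$ and restore the removed edges. We obtain a subdivision of $H$ in $G$ of length less than $1$, a contradiction.
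\end{proof}

Section~\ref{s:prelim} collects definitions and the results we quote. In Section~\ref{s:general} we show that parts of a linkage can be replaced by flows, although flows ignore the pairing of the ends. Section~\ref{s:core} constructs random cuts after which the flows we need are short. We combine the two in Section~\ref{s:ldd} to prove Theorem~\ref{t:ldd}. Theorem~\ref{t:alg} is proved in Section~\ref{s:alg} and Proposition~\ref{p:example} in Section~\ref{s:example}. We end with some questions in Section~\ref{s:remarks}.

\section{Preliminaries}\label{s:prelim}

Graphs are finite and simple, and disjoint subgraphs are vertex-disjoint. A \emph{separation} of $G$ is a pair $(A,A')$ of edge-disjoint subgraphs with union $G$. Its \emph{separator} is $V(A)\cap V(A')$, and its \emph{order} is the size of the separator. Separations $(A_0,A'_0),\dots,(A_n,A'_n)$ form a \emph{chain} if $A_{j-1}\subseteq A_j$ and $A'_{j-1}\supseteq A'_j$ for all $j$. The $j$-th \emph{block} is $A'_{j-1}\cap A_j$, and its \emph{interior} consists of its vertices outside its two separators.

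Sets $R,R'$ of the same size are \emph{linked} if there are $|R|$ disjoint paths from $R$ to $R'$. These paths form an \emph{$R$--$R'$ linkage}, in which each vertex of $R\cap R'$ is a one-vertex path. A subgraph $B$ of $G$ \emph{captures} a set $Q\subseteq V(B)$ if any two subsets of $Q$ that are linked in $G$ are linked in $B$.

\begin{OBS}\label{o:exchange}
Let $(A,A')$ be a separation with separator $S$, and let $L$ be an $R$--$R'$ linkage with $R\cup R'\subseteq V(A)$. There are sets $R_1,R_2\subseteq S$, linked in $A'$, such that for every $R_1$--$R_2$ linkage $M$ in $A'$, the graph $(L\cap A)\cup M$ contains an $R$--$R'$ linkage.
\end{OBS}

\begin{proof}
Direct $L$ from $R$ to $R'$. Its edges in $A'$ form disjoint directed paths. Let $R_1$ consist of their first vertices and $R_2$ of their last vertices, and add to both sets the vertices of $S$ on none of these paths. Replace the paths by $M$. All in-degrees and out-degrees remain at most one, they are unchanged on $R\cup R'$, and they are equal at every other vertex. Discarding cycles and unused vertices leaves an $R$--$R'$ linkage.
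\end{proof}

When a linkage $L$ is fixed, its ends are the \emph{terminals}, and a \emph{solution} is a linkage equivalent to $L$. A vertex is \emph{essential} if it lies on every solution. When edges are contracted, terminals are replaced by their images. A solution in the contracted graph lifts to a solution using only preimages of its vertices. We use the following form of the irrelevant vertex theorem; see also~\cite{KW}.

\begin{THM}[Robertson and Seymour~\cite{GM13,GM21,GM22}]\label{t:vital}
For every $p$ there is $w(p)$ such that, if $G$ has a linkage of order at most $p$ for which every vertex is essential, then $G$ has tree-width at most $w(p)$.
\end{THM}

An \emph{$r$-wall} is a subdivision of the $r\times r$ hexagonal grid. We call its vertices of degree three \emph{nails}. Since every row meets every column, the following holds.
\begin{itemize}
\item[(W)] For every $t$ there is $b(t)$ such that deleting at most $t$ vertices from any sufficiently large wall leaves a component containing all but at most $b(t)$ nails.
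\end{itemize}
A set $U$ of $9m$ vertices is \emph{$m$-unbreakable} if every separation $(A,A')$ of order less than $m$ has $|U-V(A)|<2m$ or $|U-V(A')|<2m$. The separations of order less than $m$ with $|U-V(A')|<2m$ then form a tangle. The grid theorem for tangles therefore gives the following.

\begin{THM}[Robertson, Seymour and Thomas~\cite{RSTgrid}]\label{t:wall}
For every $r$ there is $m\ge r$ such that, if $U$ is $m$-unbreakable in $G$, then $G$ contains an $r$-wall $W$ with the following property. For every separation $(A,A')$ of order less than $r$ with $|U-V(A')|<2m$, some row of $W$ is disjoint from $A$.
\end{THM}

\section{General lemmas}\label{s:general}

The goal of this section is Corollary~\ref{c:drop}. Our first two lemmas are versions of standard arguments on linked separations.

\begin{LEM}\label{l:chain}
For all $m,n,s$ there is $N$ such that the following holds. Let $D_1,\dots,D_N$ be disjoint connected subgraphs of $G$, let $q_i\in V(D_i)$, and let $Q=\{q_1,\dots,q_N\}$. Then either $Q$ has an $m$-unbreakable subset, or there is a chain $(A_0,A'_0),\dots,(A_n,A'_n)$ of separations of the same order $\lambda<m$ such that
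\begin{itemize}
\item there are $\lambda$ disjoint paths from $Q\cap V(A_0)$ to $Q\cap V(A'_n)$, and
\item $s$ of the graphs $D_i$ can be chosen in the interior of each block, with smaller indices in earlier blocks.
\end{itemize}
\end{LEM}

\begin{proof}
Colour each $2m$-subset of $Q$ according to whether its first $m$ elements are linked to its last $m$. By Ramsey's theorem we may assume that only one colour occurs. Suppose that these halves are always linked. If a separation has $2m$ vertices of $Q$ strictly on each side, then the first $m$ on one side precede the last $m$ on the other, so its order is at least $m$. Hence any $9m$ vertices of $Q$ form an $m$-unbreakable set.

Suppose that they are never linked. For $a<b$, let $\lambda(a,b)<m$ be the maximum number of disjoint paths from $\{q_i:i\le a\}$ to $\{q_i:i\ge b\}$. It does not decrease when $[a,b]$ shrinks. Choose $n+1$ long subintervals of $[1,N]$, separated by gaps of more than $s+2m$ indices. If one of them has a larger value than the whole interval, repeat inside it. After fewer than $m$ repetitions we have an interval and subintervals $[a_0,b_0],\dots,[a_n,b_n]$, all with the same value $\lambda$. The large interval provides the required paths.

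By Menger's theorem there is a separation $(A_j,A'_j)$ of order $\lambda$ with $q_i\in V(A_j)$ for $i\le a_j$ and $q_i\in V(A'_j)$ for $i\ge b_j$. Choose it with $A_j$ minimal and then $A'_j$ maximal. By submodularity these separations form a chain. All but at most $2m$ of the graphs $D_i$ with $b_{j-1}\le i\le a_j$ avoid both separators of the $j$-th block, and so lie in its interior.
\end{proof}

In the second outcome, any $\lambda$ disjoint paths from $A_0$ to $A'_n$ meet each separator once each. They therefore give a linkage \emph{across} each block, that is, a linkage in the block between its two separators.

\begin{LEM}\label{l:flex}
For all $p,m$ there is $n$ such that the following holds. Let $L$ be a linkage of order at most $p$ in $G$. Consider a chain of $n+1$ separations of the same order, less than $m$, with a linkage across every block. Then there is a block such that every essential vertex in its interior lies on every linkage across it.
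\end{LEM}

\begin{proof}
For each terminal, at most two blocks contain it without having it in both separators. So we may pass to a long run of blocks in which every terminal that occurs lies in all separators. Let $Z_j$ consist of the $j$-th separator and the terminals in $A'_j$. Let $\Phi_j$ be the set of equivalence classes of linkages in $A'_j$ with all ends in $Z_j$.

A linkage $M$ across the $j$-th block defines a bijection $Z_j\to Z_{j-1}$ fixing the terminals. It also defines an injection $\Phi_j\to\Phi_{j-1}$: extend each non-trivial path along $M$, and replace each one-vertex path by its image. Since $|\Phi_j|$ is bounded in terms of $p$ and $m$, some $j$ has $|\Phi_j|=|\Phi_{j-1}|$.

For this $j$ the injection is a bijection, whichever $M$ is used. Thus $L\cap A'_{j-1}$ is equivalent to a linkage in $M\cup A'_j$. Substituting it into $L$ gives a solution that meets the interior of the block only in $M$.
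\end{proof}

\begin{LEM}\label{l:free}
For all $p,d$ there is $r$ such that, if $G$ contains a linkage $L$ of order at most $p$ and an $r'$-wall $W$ with $r'\ge r$, then some solution avoids a connected subgraph of $W$ containing at least $d$ nails.
\end{LEM}

\begin{proof}
Suppose not. We may assume that $G$ is minimal subject to containing $W$ and a solution. Then the vertices outside $W$ and the ends of edges outside $W$ are essential.

Partition $V(W)$ into as few \emph{cells} as possible so that each cell is connected in $W$, each cell has fewer than $2d$ nails, and the graph $G'$ obtained by contracting the cells has a solution. Call a cell \emph{spare} if it is not essential in $G'$. A spare cell has fewer than $d$ nails and is incident only with edges of $W$. Every neighbouring cell has at least $d$ nails, since otherwise we could merge the two. In particular, no two spare cells are adjacent.

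Fix a solution in $G'$. Contract each spare cell into a neighbour, doing so along this solution if the cell lies on it. The resulting graph $G''$ has a solution and all its vertices are essential, so its tree-width is at most $w=w(p)$.

At most $a+2$ edges of $W$ leave a connected subset of $W$ with $a$ nails. Hence each enlarged cell has at most $d'=2d+(2d+2)d$ nails and is left by at most $d'+2$ edges of $W$. There are at most $w+1$ vertices of $G''$ whose deletion leaves no component with more than half of the nails. Delete from $W$ one end of each edge leaving a cell among these vertices. We have deleted at most $(w+1)(d'+2)$ vertices, and each remaining component has at most $d'$ nails or at most half of all nails. For large $r$ this contradicts (W).
\end{proof}

The next proof chooses a solution with few edges outside a family of paths in order to bound the tree-width. This device comes from work on Theorem~\ref{t:vital}; see for example~\cite{GST}.

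\begin{LEM}\label{l:unbreakable}
For every $p$ there is $m$ such that, for every linkage of order at most $p$ in a graph $G$, there are no $9m$ disjoint paths from essential vertices to an $m$-unbreakable set.
\end{LEM}

\begin{proof}
Choose $t,d,r,m$ in this order, each large in terms of $p$ and the previous ones. Suppose that there are $9m$ disjoint paths from the set $Y$ of essential vertices to an $m$-unbreakable set $U$. Let $W$ be given by Theorem~\ref{t:wall}. By Lemma~\ref{l:free}, some solution avoids a subtree of $W$ with at least $d$ nails. This tree is subcubic and branches only at nails, so it contains a path $\Sigma$ with more than $b(t)$ nails.

\medskip\noindent(1) \emph{There are $t$ disjoint paths from $Y$ to $\Sigma$.}\medskip

Otherwise there is a separation $(A,A')$ of order less than $t$ with $V(\Sigma)\subseteq V(A)$ and $Y\subseteq V(A')$. At least $8m$ of the paths from $Y$ to $U$ avoid $A$. Hence $|U-V(A')|<2m$, and a row of $W$ avoids $A$. This row has more than $b(t)$ nails, so by (W) at most $b(t)$ nails lie in $A$. This contradicts the choice of $\Sigma$ and proves (1).

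\medskip
Stop these paths just before they first meet $\Sigma$. We get disjoint paths $D_1,\dots,D_t$ in $G\setminus V(\Sigma)$, where $D_i$ contains a vertex $y_i\in Y$ and is joined by an edge $f_i$ to $\Sigma$. Number them so that the ends of $f_1,\dots,f_t$ occur on $\Sigma$ in this order.

Let $D=\bigcup D_i$, and choose a solution $L'$ avoiding $\Sigma$ with as few edges outside $D$ as possible. In $L'\cup D$, contract the edges of $L'\cap D$, and contract every vertex outside $L'$ along $D$ into $L'$. Call the result $G_1$, and keep the names $D_i,y_i,f_i$ for the images. Every solution in $G_1$ lifts to $L'\cup D$, and so uses every edge of $L'$ outside $D$. Every vertex of $G_1$ is a terminal or an end of such an edge. Thus $G_1$ has tree-width at most $w(p)$. By the existence of balanced separators, it has no $m_1$-unbreakable set for $m_1=w(p)+2$.

Apply Lemma~\ref{l:chain} to $G_1$ and the graphs $D_i$, with $m_1$ and $s=m_1(2m_1+1)$, to get a long chain. To each block add the edges $f_i$ of its $s$ chosen graphs $D_i$, and the minimal subpath of $\Sigma$ meeting these edges. These subpaths are disjoint. We obtain a chain with the same separators in a minor $G_2$ of $G$, and every $y_i$ is essential in $G_2$.

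Take the block of $G_2$ given by Lemma~\ref{l:flex}, and a linkage $M\subseteq G_1$ across it. Its $s$ chosen vertices $y_i$ lie on $M$, so some path $P$ of $M$ contains $2m_1+1$ of them. Let $y$ be the middle one along $P$. Since $y$ lies on every linkage across the block, Menger's theorem gives a set $F\ni y$ that separates the two separators within the block and consists of one vertex from each path of $M$. As $|F|<m_1$, it misses some $D_i$ with $y_i$ before $y$ on $P$, and some $D_j$ with $y_j$ after $y$. It also misses $\Sigma$ and $P\setminus y$. So we can cross the block avoiding $F$ by following $P,D_i,\Sigma,D_j,P$, a contradiction.
\end{proof}

\begin{COR}\label{c:drop}
For every $p$ there is $\theta\ge3$ such that the following holds. Let $G$ be the union of a subgraph $B$ and disjoint paths $J_1,\dots,J_\theta$. Suppose that $B$ captures a set $Q$ in $G$, and that $B$ contains $\theta$ disjoint paths to $Q$, one starting on each $J_i$. Then every linkage of order at most $p$ in $G$ is equivalent, for some $i$, to a linkage with no edge in $E(J_i)-E(B)$.
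\end{COR}

\begin{proof}
Let $v_i$ be the first vertex of the path from $J_i$ to $Q$. Subdivide every edge outside $B$. For each $i$ in turn, delete the new vertices of $J_i$ one at a time, starting with those farthest along $J_i$ from $v_i$, and stop if the next one is essential. If for some $i$ we never stop, we are done.

Otherwise, in the remaining graph each $J_i$ contains an essential vertex outside $B$, joined to $v_i$ along $J_i$, and $B$ still captures $Q$. We obtain $\theta$ walks from these vertices to $Q$, with each vertex on at most two of the walks. By Menger's theorem there are $\theta/2$ disjoint paths from essential vertices outside $B$ to $Q$.

Apply Lemma~\ref{l:chain} to these paths and their ends in $Q$, with $m$ from Lemma~\ref{l:unbreakable}, $n$ from Lemma~\ref{l:flex} and $s=1$. The first outcome is impossible. In the second, the $\lambda$ paths can be chosen in $B$, because $B$ captures $Q$. So every block has a linkage across it within $B$, and also an essential interior vertex outside $B$. This contradicts Lemma~\ref{l:flex}.
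\end{proof}

\section{Short paths to a core}\label{s:core}

From now on $p$ is fixed, $\theta$ is given by Corollary~\ref{c:drop}, and implicit constants depend only on $p$. In this section and in Lemma~\ref{l:step} we fix reals $0<\delta_0\le\delta$ and an integer $\ell\ge1$, and assume that
\[ x(G)\le 2^\ell\delta_0\qquad\text{and}\qquad x(e)\le\delta\ \text{ for every edge }e. \]

We start with region growing for a single flow, using a truncated exponential radius as in~\cite{Bartal}.

\begin{LEM}\label{l:cut}
Let a graph have edge lengths $y$, let $\Delta>0$, and suppose that no $t$ disjoint paths from $R$ to $R'$ have total length at most $\Delta$. There is a random partition $(I,F,O)$ of the vertices with $|F|<t$ and $R\cap O=R'\cap I=\emptyset$ such that every edge $e$ joins $I$ to $O$ with probability at most
\[ \frac{t\ell\,y(e)}{\Delta}\Bigl(\Pr[e\text{ has an end in }I]+2^{1-\ell}\Bigr). \]
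\end{LEM}

\begin{proof}
If there are no $t$ disjoint paths at all, use Menger's theorem. Otherwise, duality for minimum-cost flows gives numbers $z_v\ge0$ and $D$ with $tD-\sum_v z_v\ge\Delta$ such that $y(P)+\sum_{v\in V(P)}z_v\ge D$ for every path $P$ from $R$ to $R'$. Let $d(v)$ be the distance from $R$ to $v$ in these edge and vertex lengths, not counting $z_v$. For $\tau\in[0,D)$, let
\[ I_\tau=\{v:d(v)+z_v\le\tau\},\qquad O_\tau=\{v:d(v)>\tau\}, \]
and let $F_\tau$ consist of the other vertices. Since $\int_0^D(t-|F_\tau|)\,d\tau\ge\Delta$, the set of $\tau$ with $|F_\tau|<t$ has measure at least $\Delta/t$. Parametrize an initial part of this set by its measure $s\in[0,\Delta/t]$, and choose $s$ with density proportional to $\exp(-\rho s)$, where $\rho=t\ell/\Delta$.

An edge $e$ has an end in $I$ from some value $s_0$ on, and can join $I$ to $O$ only for $s_0\le s<s_0+y(e)$. The density is decreasing, and its value at $s_0$ is $\rho\bigl(\Pr[s\ge s_0]+1/(\exp(\ell)-1)\bigr)$. The bound follows.
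\end{proof}

To \emph{cut} means to apply Lemma~\ref{l:cut} and delete the edges between $I$ and $O$.

\begin{LEM}\label{l:balls}
There is a random $X\subseteq E(G)$ with $\Pr[e\in X]=O(\ell x(e)/\delta)$ such that every component of $G\setminus X$ lies in a ball of radius $2\delta$ in $G$.
\end{LEM}

\begin{proof}
While some vertex $v$ is at distance more than $2\delta$ from a vertex of its component, cut between the vertices within distance $\delta$ of $v$ and those at distance more than $2\delta$, with $t=1$ and $\Delta=\delta$. Then set $I$ aside. The edges meeting $I$ have total length at least $\delta$, so there are at most $2^\ell$ steps. Each edge meets $I$ in at most one step. Now sum the bounds of Lemma~\ref{l:cut}.
\end{proof}

The next lemma deals with all flows into a small set $K$, the \emph{core}, at once. There are too many such flows to cut them independently. We therefore give the cuts ranks, and let a cut ignore edges that earlier cuts of at least the same rank have already put at risk.

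\begin{LEM}\label{l:core}
Let $K\subseteq V(G)$ with $|K|\le9\theta^2$, and let $\Delta\ge6\theta\delta$. There are a random set $X\subseteq E(G)$ with $\Pr[e\in X]=O(\ell^2x(e)/\Delta)$ and a vertex set $Y\supseteq K$, depending on $X$, such that $\Gamma=G\setminus X$ has the following properties.
\begin{enumerate}
\item[(i)] Every component of $\Gamma\setminus Y$ has fewer than $\theta$ neighbours.
\item[(ii)] Some subgraph of length $O(\Delta)$ captures $K$ in $\Gamma$.
\item[(iii)] Given $3\theta(\ell+2)$ disjoint paths in $\Gamma$, each of length at least $\delta$ and with more than $2\theta^2$ vertices in $Y$, some $\theta$ of them are joined to $K$ by disjoint paths in $\Gamma$ of total length $O(\ell^2\Delta)$.
\end{enumerate}
\end{LEM}

\begin{proof}
We delete edges in steps, and write $\Gamma$ for the current graph. Along the way we create \emph{regions}. A region is a pair $(I,F)$ of disjoint vertex sets such that $I\cap K=\emptyset$, $|F|<\theta$, and all neighbours of $I$ outside $I$ lie in $F$. Its graph has vertex set $I\cup F$ and contains the edges of $\Gamma$ meeting $I$. Each region has a positive integer \emph{rank}.

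The \emph{height} of a vertex is the largest rank of a region containing it in $I$, or $0$ if there is none. The \emph{level} of an edge is the larger height of its ends. A region \emph{owns} the edges whose level rose when it was created. Let $x_r$ agree with $x$ on the edges of level at most $r$ and be zero elsewhere. A \emph{$0$-seed} is a minimal path of length at least $\delta_0$ whose vertices all have height $0$; its length is at most $2\delta$. For $r\ge1$, an \emph{$r$-seed} is a vertex of height at most $r$ in the set $F$ of a region of rank $r$.

Start with no regions, and apply the following rules for as long as possible.
\begin{itemize}
\item[(R1)] If two subsets of $K$ are linked in $\Gamma$, but not by a linkage of length at most $\Delta$, cut between them, with $t$ equal to their size.
\item[(R2)] Do the same for two subsets of $F$ in the graph of a region $(I,F)$, giving length zero to the edges that it does not own.
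\item[(R3)] Suppose that $R$ consists of one vertex from each of $3\theta$ disjoint $r$-seeds, and that no $\theta$ disjoint paths from $R$ to $K$ have $x_r$-length at most $2\Delta$. Obtain $y$ from $x_r$ by giving length zero to the edges of these seeds, which removes at most $6\theta\delta\le\Delta$ of length. Cut between $R$ and $K$ with lengths $y$ and $t=\theta$, and make $(I,F)$ a region of rank $r+1$.
\end{itemize}

\noindent(1) \emph{The process stops, all ranks are at most $\ell+1$, and each edge $e$ is deleted with probability $O(\ell^2x(e)/\Delta)$.}\medskip

In (R3), at least $2\theta$ of the seeds avoid $F$. They lie in $I$, and so never serve as $r$-seeds again. Thus each region of rank $1$ raises edges of total length at least $\delta_0$ from level $0$, and there are at most $2^\ell$ such regions. For $r\ge1$, a region of rank $r$ supplies fewer than $\theta$ $r$-seeds, so there are at most half as many regions of rank $r+1$ as of rank $r$. Hence the ranks are at most $\ell+1$, and there are at most $2^{\ell+1}$ regions. A pair of sets treated by (R1) or (R2) is no longer linked afterwards. So (R1) is used $O(1)$ times, and (R2) is used $O(1)$ times for each region.

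An edge is owned by at most $\ell+1$ regions, so (R1) and (R2) delete it with probability $O(\ell^2x(e)/\Delta)$. In (R3), if $y(e)>0$ and $e$ has an end in $I$, then $e$ is deleted or its level rises. This happens at most $\ell+2$ times. Summing the conditional bounds of Lemma~\ref{l:cut} over all uses of (R3) gives at most $(\ell+6)\theta\ell x(e)/\Delta$. This proves (1).

\medskip
From now on we consider the final graph. Since (R1) does not apply, (ii) holds.

\medskip\noindent(2) \emph{Let $s\ge1$. Suppose that a path has an edge of level $s$, and that none of its internal vertices is an $s'$-seed with $s'\ge s$. Then one region of rank $s$ owns all its edges.}\medskip

Let $e,f$ be consecutive edges with common end $v$, where $e$ has level $s$. Then $v$ has height at most $s$. If a region of rank $s'\ge s$ contained just one of $e,f$, then $v$ would be an $s'$-seed. Continuing along the path, we see that all its edges lie in the same regions of rank at least $s$. These regions all have rank $s$, and the earliest of them owns the edges. This proves (2).

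\medskip\noindent(3) \emph{If $R$ consists of one vertex from each of $3\theta$ disjoint $r$-seeds, then there are $\theta$ disjoint paths from $R$ to $K$ of length $O(\ell^2\Delta)$.}\medskip

Since (R3) does not apply, there is such a linkage of $x_r$-length at most $2\Delta$. Let $s>r$, and let $L$ consist of $\theta$ disjoint paths from $R$ to $K$. We find another such linkage of $x_s$-length at most $x_{s-1}(L)+O(\ell\Delta)$. As $x_{\ell+1}=x$, this suffices.

Go through the regions $(I,F)$ of rank $s$ from the latest to the earliest. No vertex of $R\cup K$ is in $I$. By Observation~\ref{o:exchange} and (R2), we can reroute $L$ within the region so that its edges owned by the region have length at most $\Delta$. The new edges have level at least $s$, and no later region of rank $s$ owns them. In the end $x_{s-1}(L)$ has not increased, and each region of rank $s$ owns at most $\Delta$ of the length of $L$.

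Follow each path of $L$ from $R$. Stop when it reaches $K$ or when, for some $s'\ge s$, it has met $3\theta$ $s'$-seeds. By (2), the edges of level $s$ on this initial segment have length $O(\ell\Delta)$. In the second case add $\theta$ disjoint paths from these seeds to $K$. By (R3) we can choose them with $x_{s'}$-length, and hence $x_s$-length, at most $2\Delta$.

The union of the segments and the added paths has $x_s$-length at most $x_{s-1}(L)+O(\ell\Delta)$. A set of fewer than $\theta$ vertices misses one of the segments and, if that segment does not reach $K$, one of the paths added for it. So by Menger's theorem the union contains $\theta$ disjoint paths from $R$ to $K$. This proves (3).

\medskip
It remains to choose $Y$, which plays the role of an unbreakable bag in~\cite{CLPPS}. For $D\subseteq E(\Gamma)$, let $\partial D$ be the set of ends of edges of $D$ that lie in $K$ or are incident with an edge outside $D$. Partition $E(\Gamma)$ into sets $D$ with $|\partial D|<\theta$ so that $Y=K\cup\bigcup\partial D$ is as small as possible. Such a partition exists as $\theta\ge3$, and (i) holds. By refining, we may assume that each part is a single edge within $Y$ or the set of edges meeting one component of $\Gamma\setminus Y$.

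\medskip\noindent(4) \emph{Every region $(I,F)$ has $|Y\cap I|\le\theta^2$.}\medskip

Let $A$ be its edge set, so $\partial A\subseteq F$. A part with edges both in $A$ and outside $A$ belongs to a component of $\Gamma\setminus Y$ meeting $F$. Hence $A$ and these parts are at most $\theta$ sets. Any two sets satisfy
\[ |\partial(D-D')|+|\partial(D'-D)|\le|\partial D|+|\partial D'|, \]
so we can remove their intersection from one of them without increasing the size of its boundary. In this way make our sets disjoint, keeping their union. Together with the parts disjoint from $A$, they form an admissible partition whose set $Y'$ satisfies $|Y'|\le|Y-I|+\theta^2$. This proves (4).

\medskip
Consider a path as in (iii). By (4) it is not contained in a region. By (2) it contains an $r$-seed with $r\ge1$, or all its edges have level $0$ and it contains a $0$-seed. So $3\theta$ of the given paths contain $r$-seeds for the same $r$, and (3) gives (iii).
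\end{proof}

\section{Shortening linkages}\label{s:ldd}

We first construct a random cut after which every long linkage can be shortened a little.

\begin{LEM}\label{l:step}
There is an integer $c_0$, depending only on $p$, for which the following holds. There is a random $X\subseteq E(G)$ with $\Pr[e\in X]=O(\ell^2x(e)/\delta)$ such that every linkage $L$ of order at most $p$ in $G\setminus X$ with $x(L)\ge c_0\ell^6\delta$ is equivalent to a linkage in $G$ of length at most $\bigl(1-\frac1{c_0\ell^2}\bigr)x(L)$.
\end{LEM}

\begin{proof}
Let $\Delta=c_1\ell^2\delta$ for a large constant $c_1$. Give each vertex $v$ the \emph{weight} $\mu(v)$ equal to the total length of its edges in $G$. We build a rooted tree whose \emph{nodes} are vertex sets, with root $V(G)$, and delete edges as we go.

When a node $Z$ is created, its set $S_Z$ of neighbours in the current graph has size less than $\theta$. Let $G_Z$ have vertex set $Z\cup S_Z$ and contain the current edges meeting $Z$. If $\mu(Z)\le\delta$, then $Z$ is a leaf and $\Gamma_Z=G_Z$.

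Otherwise we choose a core. For $i=1,\dots,\theta$, look for a ball of radius $2\delta$ and weight more than $\mu(Z)/2$ in the graph $G_Z[Z]\setminus(T_1\cup\dots\cup T_{i-1})$. If there is none, apply Lemma~\ref{l:balls} to this graph and stop looking. If there is one, take a shortest-path tree of the ball. Let $T_i$ be a non-empty set of at most $8\theta$ of its vertices whose removal splits the tree into components of weight at most $\mu(Z)/(8\theta)$. The \emph{$i$-route} of a vertex in the ball is a minimal path in the tree from that vertex to $T_i$. Its length is at most $4\delta$.

Let $K_Z$ be the union of $S_Z$ and the sets $T_i$ found. Apply Lemma~\ref{l:core} to what is left of $G_Z$, with core $K_Z$. We get a graph $\Gamma_Z$, a set $Y_Z$, and a subgraph $B_Z$ of length $O(\Delta)$ capturing $K_Z$ in $\Gamma_Z$. The children of $Z$ are the vertex sets of the components of $\Gamma_Z\setminus Y_Z$.

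If all $\theta$ balls were found, we condition on the following event: for every $i$, the vertices whose $i$-route loses an edge have weight at most $\mu(Z)/8$. A route loses an edge with probability $O(1/c_1)$. By Markov's inequality the event has probability at least $1/2$ when $c_1$ is large, so conditioning at most doubles the deletion probabilities.

\medskip\noindent(1) \emph{Every child $Z'$ of $Z$ has $\mu(Z')\le\frac34\mu(Z)$.}\medskip

If Lemma~\ref{l:balls} was used, then $Z'$ lies in a ball of weight at most $\mu(Z)/2$. Otherwise, $S_{Z'}$ misses one of the $\theta$ disjoint sets $T_i$. The vertices whose $i$-route meets $S_{Z'}$ have weight at most $\mu(Z)/8$. So vertices of total weight at least $\mu(Z)/4$ are joined to $T_i\subseteq Y_Z$ in $\Gamma_Z\setminus S_{Z'}$, and they are not in $Z'$. This proves (1).

\medskip
Thus the tree has depth $O(\ell)$. An edge belongs to $G_Z$ for at most one node $Z$ at each depth, and is deleted there with probability $O(\ell x(e)/\delta)$. So the set $X$ of all deleted edges satisfies the required bound.

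Let $L$ be as in the statement, and let $w=x(L)$. Call $Z$ \emph{heavy} if $x(L\cap\Gamma_Z)\ge\eta w/\ell^2$, where $\eta>0$ is a small constant chosen below. We take $c_0>1/\eta$, so that $\eta w/\ell^2>\delta$. The root is heavy, the parent of a heavy node is heavy, and no node of weight at most $\delta$ is heavy.

We will find disjoint subpaths $J_1,\dots,J_\theta$ of $L$, each of length $\Omega(w/\ell^2)$, a subgraph $B_0$ of $G$ of length $O(\ell^2\Delta)$, and a set $Q$. They will satisfy the hypotheses of Corollary~\ref{c:drop} in $L\cup B_0$, with
\[ B=B_0\cup\bigl(L\setminus(E(J_1)\cup\dots\cup E(J_\theta))\bigr). \]
The corollary then gives an equivalent linkage of length at most $w-\Omega(w/\ell^2)+O(\ell^4\delta)$, which proves the lemma for large $c_0$.

\medskip\noindent\emph{Case 1: there are $2\theta+p$ heavy nodes, none an ancestor of another.}

For each of them, $L\cap\Gamma_Z$ has at most $\theta+p$ non-trivial components, and each is a whole path of $L$ or has an end in $S_Z$. Choose a longest one. At most $p$ of the chosen paths are whole paths of $L$. The others are edge-disjoint subpaths of $L$, so some $\theta$ of them are disjoint. Call these $J_1,\dots,J_\theta$ and their nodes $Z_1,\dots,Z_\theta$.

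Let $B_0=\bigcup B_{Z_i}$ and $Q=\bigcup S_{Z_i}$. Each $J_i$ meets $Q$. The graph $\Gamma_{Z_i}$ meets $Q$ and the rest of $L\cup B_0$ only in $S_{Z_i}$. By Observation~\ref{o:exchange}, any linkage between subsets of $Q$ can be rerouted so that within each $\Gamma_{Z_i}$ it uses only $B_{Z_i}$. Hence $B$ captures $Q$.

\medskip\noindent\emph{Case 2: there are no such nodes.}

Then there are $O(\ell)$ heavy nodes, each with $O(1)$ heavy children. Assign each edge of $L$ to the deepest heavy node $Z$ for which it lies in $\Gamma_Z$. Some node $Z$ receives length $\Omega(w/\ell)$. Its edges form $O(1)$ paths, since their ends are terminals or neighbours of $Z$ or of a heavy child. As edges have length at most $\delta$, the longest of these paths contains $3\theta(\ell+2)$ disjoint subpaths, each of length at least $c_2w/\ell^2$. Here $c_2>0$ does not depend on $\eta$.

Split one of these subpaths at the vertices of $Y_Z$. Each piece is a single edge or lies in $\Gamma_{Z'}$ for a child $Z'$ that is not heavy, so its length is less than $\eta w/\ell^2$. With $\eta=c_2/(2\theta^2+2)$, every subpath therefore has more than $2\theta^2$ vertices in $Y_Z$. By Lemma~\ref{l:core}(iii), some $\theta$ of them, say $J_1,\dots,J_\theta$, are joined to $Q=K_Z$ by disjoint paths in $\Gamma_Z$ of total length $O(\ell^2\Delta)$. Let $B_0$ be the union of these paths and $B_Z$. Since $S_Z\subseteq K_Z$, Observation~\ref{o:exchange} with separator $K_Z$ shows that $B$ captures $Q$.
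\end{proof}

The shorter linkage may use edges of $X$. To shorten it repeatedly we use several layers of cuts.

\begin{proof}[Proof of Theorem~\ref{t:ldd}]
Choose $\ell=O(\log m)$ with $2^\ell\ge c_0\ell^6m^2$. Let $\delta=\Lambda/(c_0\ell^6)$ and $\delta_0=\delta/m$, so that $x(G)\le2^\ell\delta_0$. Obtain $G_0$ from $G$ by deleting the edges longer than $\delta$. For $i=1,\dots,t$, where $t=c_0\ell^3$, obtain $G_i$ by applying Lemma~\ref{l:step} to $G_{i-1}$ and deleting the resulting set. Let $X=E(G)-E(G_t)$. Then
\[ \Pr[e\in X]=O(t\ell^2x(e)/\delta)=O(\ell^{11}x(e)/\Lambda). \]
Take a linkage of order at most $p$ in $G_t$. While its length exceeds $\Lambda$, Lemma~\ref{l:step} replaces it by a shorter equivalent linkage in the preceding graph of the sequence. After $t$ such steps its length would be at most $\exp(-\ell)\,x(G)\le\delta_0\le\Lambda$.
\end{proof}

\section{Shortest disjoint paths}\label{s:alg}

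For fixed $p$, a linkage joining $p$ given pairs can be found in polynomial time if one exists~\cite{GM13}. So we may assume that the optimum $\mathrm{opt}$ is finite and positive. By trying polynomially many values, we may also assume that we know $\omega$ with $\mathrm{opt}\le\omega\le2\,\mathrm{opt}$.

\begin{proof}[Proof of Theorem~\ref{t:alg}(i)]
Delete the edges longer than $\omega$, and add $\omega/n$ to every length. The optimum is now at most $2\omega$. Apply Theorem~\ref{t:ldd} with $m=n^3$ and $\Lambda=c'\omega\log^{11}n$ for a large constant $c'$. A fixed optimal linkage avoids $X$ with probability at least $1/2$. In that case find any solution in $G\setminus X$, and shorten it to length at most $\Lambda$.

We check that this takes expected polynomial time. For large $n$ all lengths are at least $\delta_0$, so the $0$-seeds are single edges. The rules (R1)--(R3) can thus be tested and applied using polynomially many minimum-cost flow computations. Each use of (R3) raises the height of a vertex, so there are polynomially many steps. The set $Y$ in Lemma~\ref{l:core} need not be minimum: start with single edges, and repeat the improvement in the proof of (4) while some region violates (4). The conditioning in Lemma~\ref{l:step} is done by repeated trials. Finally, to apply Corollary~\ref{c:drop}, run the algorithm of~\cite{GM13} for each of the $\theta$ choices of $i$.
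\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:alg}(ii)]
Start with the spanning subgraph $B$ formed by the edges of length at most $\omega/n^2$. A \emph{move} either adds one edge to $B$, or chooses two linked sets of size at most $\theta$ and adds a linkage between them with the least length outside $B$. There are polynomially many moves, and each takes polynomial time. We claim that some sequence of $O(\log n)$ moves produces a subgraph of length $O(\omega)$ containing a solution. It then suffices to try all such sequences.

For the analysis we keep a solution $L$, initially an optimal one. Let $\rho$ be its length outside $B$, and let $\gamma=1/(3p\theta)$. If $L$ has an edge outside $B$ of length at least $\gamma\rho$, add it. Otherwise $L$ has disjoint subpaths $J_1,\dots,J_\theta$, each with length at least $\gamma\rho$ outside $B$. Let $Q$ consist of one vertex from each. While two subsets of $Q$ are linked in $B\cup L$ but not in $B$, make the corresponding move. There are at most $4^\theta$ such moves, each adding length at most $\rho$. Now $B$ captures $Q$ in $B\cup L$. Apply Corollary~\ref{c:drop} to $B$ together with the edges of $L$ outside the paths $J_i$. It gives a solution in $B\cup L$ avoiding $E(J_i)-E(B)$ for some $i$, and we take this as the new $L$.

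In either case the round adds length at most $4^\theta\rho$ and decreases $\rho$ by at least $\gamma\rho$. So $B$ always has length at most $(1+4^\theta/\gamma)\omega$. After $O(\log n)$ rounds we have $\rho\le\omega/n^2$, and then $L\subseteq B$.
\end{proof}

\section{Graphs with large edit distance and small fractional capacity}\label{s:example}

\begin{proof}[Proof of Proposition~\ref{p:example}]
For (i) we use the usual examples of large girth. There is an integer $d$ such that every $n$-vertex graph in $\C$ has at most $dn$ edges. Take $G$ with $n$ vertices, $(d+1)n$ edges and girth $\Omega(\log n)$. Then $e_\C(G)\ge n$. Every subgraph outside $\C$ contains a cycle, so $\nu^*_\C(G)=O(n/\log n)$.

For (ii), let $n\ge3$. Obtain $H_n$ from a cycle of length $n$ by replacing every edge by $n^2-n$ paths of length two, and obtain $G_n$ in the same way with $n^2$ paths. Let $\C$ consist of the graphs containing no subdivision of any $H_n$. After deleting $n$ edges, $G_n$ still contains $H_n$, so $e_\C(G_n)>n$.

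In $G_n$, only consecutive vertices of the original cycle are joined by three internally disjoint paths. Hence $G_n$ contains a subdivision of $H_{n'}$ only when $n'=n$. Every subgraph of $G_n$ outside $\C$ therefore has at least $|E(H_n)|$ edges, and $\nu^*_\C(G_n)\le n^2/(n^2-n)\le3/2$.
\end{proof}

\section{Concluding remarks}\label{s:remarks}

The set $X$ in Theorem~\ref{t:ldd} does not depend on the terminals. The theorem therefore gives an approximate duality for any number of linkage problems at once. For $p=1$ this compares multicuts with multicommodity flows, as in~\cite{GVY}.

\begin{COR}
Let $G$ have edge capacities at least $1$. Let $\mathcal L$ be a family of linkages of order at most $p$ in $G$, each with an edge, that is closed under equivalence. If a maximum fractional packing of $\mathcal L$ has value $k$, then a set of edges of total capacity $O(k\log^{11}(k+2))$ meets every member of $\mathcal L$.
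\end{COR}

\begin{proof}
An optimal dual solution $x$ has $x(G)\le k$. Apply Theorem~\ref{t:ldd} with $\Lambda=1/2$.
\end{proof}

By guessing the branch vertices and their neighbours, Theorem~\ref{t:alg} extends to finding a shortest subdivision, and hence a shortest minor model, of any fixed graph.

Our constants come from Ramsey's theorem and Theorem~\ref{t:vital}, and are very large. We have not optimized the exponent $11$. Proposition~\ref{p:example} only shows that it must be at least $1$.

\begin{QUE}
Do Theorems~\ref{t:main} and~\ref{t:ldd} hold with a single logarithmic factor?
\end{QUE}

Our proof works entirely with the dual linear program, and so gives no control over the weights in the packing.

\begin{QUE}
Does a nearly linear bound as in Theorem~\ref{t:main} hold when the weights are restricted to multiples of $1/2$?
\end{QUE}

\end{document}
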